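\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\vep}{\varepsilon}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[An entropy threshold for ergodicity]
{An entropy threshold for the ergodicity of $\Z$-periodic translation surfaces}
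\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion which decides whether the flow on a recurrent
$\Z$-cover of a translation surface is ergodic in almost every
direction. The surface is arbitrary. The class defining the cover
must lie in a rational subbundle of the Hodge bundle with Zariski
dense symplectic monodromy, whose zero holonomy part has rank at
least four and a simple top Lyapunov exponent $\lambda$. To the
subbundle we attach an entropy $h$. The flow is ergodic in almost
every direction if $h>\lambda$, and non-ergodic in almost every
direction if $h<\lambda$. Both cases occur. In particular, we
construct recurrent $\Z$-covers of square-tiled surfaces which are
non-ergodic in almost every direction, although they have none of
the first integrals behind the examples of Fr\k{a}czek and Ulcigrai.
\end{abstract}
\maketitle

\section{Introduction and main results}

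On a compact translation surface the flow in almost every direction
is ergodic \cite{KMS}. The simplest non-compact translation surfaces
are the $\Z$-covers of compact ones. They arise, for instance, when
a rational billiard in a periodic band is unfolded. A homology class
$\gamma$ defines such a cover, and the flow on it is recurrent in
almost every direction exactly when $\gamma$ has zero holonomy
\cite{HoW}. The basic problem is to tell which recurrent covers are
ergodic in almost every direction.

Hubert and Weiss \cite{HuW} proved ergodicity for covers which are
lattice surfaces and contain an infinite strip. There $\gamma$ is
not expanded by renormalization. Fr\k{a}czek and Ulcigrai \cite{FU}
proved non-ergodicity when $\gamma$ lies in a rational invariant
subbundle of \emph{rank two} with non-zero Lyapunov exponents. This
applies to the band with barriers, to the wind-tree model and to all
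square-tiled surfaces of genus two; see \cite{FH} for $\Z^d$-covers.
Their argument amounts to the construction of a \emph{first
integral}. By this we mean a bounded measurable invariant function
$F\neq0$ which the generator of the deck group multiplies by
$e^{2\pi i\xi}$, for some $\xi\notin\Z$. Fr\k{a}czek and Schmoll
\cite{FS} recorded the conjecture that a positive Lyapunov exponent
of $\gamma$ always forces non-ergodicity. The more recent ergodicity
theorems of \cite{CR,ABT,HT} are of another kind, since they use
randomly placed discontinuities or slits.

In this paper we treat subbundles of arbitrary rank with large
monodromy. From rank four on there are no first integrals, but this
does not make the flow ergodic. Ergodicity is decided by comparing
the Lyapunov exponent with an entropy (Theorem~\ref{main}), and the
comparison can go either way (Theorem~\ref{examples} and
Corollary~\ref{strata}).

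\subsection{$\Z$-covers and full subbundles}
Let $(M,\omega)$ be a compact translation surface of area one and
genus at least two. Put $\hol(c)=\int_c\omega$ and let
$\ip{\cdot}{\cdot}$ be the intersection form. A primitive class
$\gamma\in H_1(M,\Z)$ defines a connected $\Z$-cover
$\widetilde M_\gamma$, through the homomorphism $\ip{\gamma}{\cdot}$.

Let $\cM$ be the $SL(2,\R)$-orbit closure of $(M,\omega)$ and let
$\mu$ be its affine probability measure \cite{EM,EMM}. We freely
replace $\cM$ by a connected finite cover. A \emph{rational
subbundle} is a symplectic subspace $K\subset H_1(M,\Q)$ preserved
by the monodromy of $\cM$. We write $K_\R=K\otimes\R$ and
\[
K^0=K_\R\cap\ker\hol,\qquad \dim K^0=2r .
\]
Let $\lambda(K)$ be the top Lyapunov exponent of the
Kontsevich--Zorich cocycle on $K^0$.

\begin{definition}
A rational subbundle with $r\geq1$ is \emph{full} if its monodromy
is Zariski dense in $Sp(K_\R)$ and the exponent $\lambda(K)$ is
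simple.
\end{definition}

Over a lattice surface the first condition implies the second
\cite{EMat,BF}. The whole homology of a component of a stratum is
full \cite{Fi,AV}, and so is the homology of the underlying surface
over a component of a stratum of quadratic differentials of positive
genus \cite{BDGGS}. The subbundles used in \cite{FU} are full and
two-dimensional.

\subsection{The threshold}
Let $K_*$ be the image of $H_1(M,\Z)$ under the symplectic
projection to $K$, and let $\widetilde M_K$ be the corresponding
cover, with deck group $K_*$. Tile it by translates of a bounded
fundamental domain. A segment of trajectory spends a proportion
$p_a$ of its time in the tile $a\in K_*$. We call
$-\sum_a p_a\log p_a$ its \emph{occupation entropy}. By
Lemma~\ref{entropy} there is a number $h(K)\in[0,1]$ such that, on
$\mu$-almost every surface, vertical segments of length $T$ have
occupation entropy
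\begin{equation}\label{occupation}
h(K)\log T+o(\log T).
\end{equation}
So a trajectory of length $T$ spreads over about $T^{h(K)}$ tiles of
$\widetilde M_K$, while its projection to $\widetilde M_\gamma$
extends over about $T^{\lambda(K)}$ tiles.

\begin{theorem}\label{main}
Let $(M,\omega)$ be any translation surface, let $K$ be a full
subbundle over its orbit closure, and let $\gamma\in K$ be a
primitive integer class with $\hol(\gamma)=0$.
\begin{itemize}
\item[(1)] If $h(K)>\lambda(K)$ and $r\geq2$, then the flow on
$\widetilde M_\gamma$ is ergodic in almost every direction.
\item[(2)] If $h(K)<\lambda(K)$, then the flow on
$\widetilde M_\gamma$ is non-ergodic in almost every direction.
\end{itemize}
Moreover, if $r\geq2$, then in almost every direction the flow has
no first integral, whatever the value of $h(K)$.
\end{theorem}

We leave open the case $h(K)=\lambda(K)$, the case $r=1$ with
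$\dim K=4$, and subbundles which are not full.

\subsection{The two phases}
Part (2) is an obstruction to ergodicity which the monodromy group
does not detect.

\begin{theorem}\label{examples}
For every sufficiently large $r$ there are a square-tiled surface
and a full subbundle $K\subset\ker\hol$ of dimension $2r$ with
$h(K)<\lambda(K)$. For every primitive $\gamma\in K$ and almost
every direction, the flow on $\widetilde M_\gamma$ is recurrent, has
uncountably many ergodic components, and has no first integral.
\end{theorem}

We can compute $h(K)$ exactly in one case: it equals $1$ if $\hol$
does not vanish on $K$. Since $\lambda(K)<1$, we obtain examples of
the other phase.

\begin{corollary}\label{strata}
Suppose that $(M,\omega)$ has genus at least three and that its
orbit is dense in a component of a stratum. Then on every connected
recurrent unramified $\Z$-cover the flow is ergodic in almost every
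direction.
\end{corollary}

Almost every surface in a hyperplane $\hol(\gamma)=0$ of period
coordinates has a dense orbit. Indeed, there are countably many
orbit closures, and their tangent spaces project to symplectic
subspaces of absolute cohomology \cite{EMM,AEM}. The exponent of
$\gamma$ is then positive, so the conjecture mentioned above fails.

\subsection{Outline and structure of the paper}
Renormalization writes the displacement in $\widetilde M_\gamma$ as
a sum of conditionally independent integers of exponentially growing
size. Its law is an integer analogue of a Bernoulli convolution, and
$h(K)$ is the analogue of Garsia's entropy \cite{Ga}.

Section~\ref{sec:KZ} contains the facts that we need about the
Kontsevich--Zorich cocycle, and Section~\ref{sec:towers} describes
the sums. In Section~\ref{sec:dim} we prove a version of Hochman's
dimension formula \cite{Ho}; random versions for finitely many
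systems appear in \cite{SSS}. Ergodicity is proved in
Section~\ref{sec:erg}. There we use Shmerkin's idea \cite{Sh1} of
splitting a measure into a factor of full dimension and a factor
with Fourier decay. The decay comes from a counting argument in the
spirit of Erd\H{o}s, Kahane and Avila--Forni \cite{AF}.
Non-ergodicity is proved in Section~\ref{sec:nonerg}, where the
additive input is Shmerkin's inverse theorem \cite{Sh2}.
Section~\ref{sec:final} contains the proof of
Theorem~\ref{examples}. The proof of Lemma~\ref{LD} is given in the
Appendix.

\section{The Teichm\"uller flow and the Kontsevich--Zorich cocycle}
\label{sec:KZ}

Fix a full subbundle $K$ and write $\lambda=\lambda(K)$. Put
$g_t=\operatorname{diag}(e^t,e^{-t})$ and
$u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$.
We use the Hodge norm $\|\cdot\|_X$ on homology and its exterior
powers. Along an orbit $X_t=g_tX_0$ we denote it by $\|\cdot\|_t$.
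For a homology class $v$ the function $\log\|v\|_t$ is
$1$-Lipschitz, and $u_s$ with $|s|\leq1$ changes the norm of $v$ by
a factor at most $2$ \cite{Fo}. We use the following results.

\begin{itemize}
\item[(K1)] Either $K^0=K_\R$ over all of $\cM$, or $K_\R$ is
Poincar\'e dual to the projection of $T\cM$ to absolute cohomology
\cite{Wr}. In this second, \emph{tangent}, case $K_\R$ is the Hodge
orthogonal sum of $K^0$ and the plane $H^{st}$ dual to
$\Re\omega,\Im\omega$.
\item[(K2)] The exponents $\lambda=\lambda_1>\lambda_2\geq\dots\geq
\lambda_{2r}=-\lambda$ of $K^0$ satisfy $\lambda<1$ \cite{Fo} and
$\lambda_r>0$ \cite[Theorem 1.1]{Fi}.
\item[(K3)] The algebraic hull of the $SL(2,\R)$-cocycle on $K^0$ is
$Sp(K^0)$ \cite[Theorem 1.1]{EFW}.
\item[(K4)] If the orbit of $X$ is dense in $\cM$, then for almost
every $s$ the orbit $(g_tu_sX)_{t\geq0}$ equidistributes with
respect to $\mu$ \cite{CE}.
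\end{itemize}

In \cite{CE}, (K4) is stated for rotations. This is equivalent,
since $u_s$ is a lower triangular matrix times a rotation. The flow
$g_t$ is mixing on $\cM$, on its connected finite covers, and on the
space $\cM^*$ of pairs $(X,x)$ with $x\in X$. Since an ergodic
measure is extremal, (K4) also holds on finite covers and along each
progression of times $L\N$.

Let $X=(M,\omega)$ and $\gamma$ be as in Theorem~\ref{main}. The
vertical flow on $u_sX$ is, up to speed, the flow on $X$ in
direction $(-s,1)$. We apply our arguments to finitely many
rotations of $X$. So we may assume that $X$ has no horizontal saddle
connection, and it suffices to study the vertical flow on $u_sX$ for
almost every $s\in[0,1)$. \emph{Statements about almost every $s$
refer to the orbit $X_t=g_tu_sX$.}

\subsection{Adapted vectors}
Let $e^{2L}$ be an integer and put
$s_n=e^{-2nL}\lfloor e^{2nL}s\rfloor$. A sequence $(w_n(s))_{n\geq0}$
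is \emph{adapted} if $w_n(s)$ depends only on $s_n$. The Hodge norm
$\|\cdot\|'_n$ of $g_{nL}u_{s_n}X$ is adapted, and on homology it is
within a factor $2$ of $\|\cdot\|_{nL}$.

\begin{lemma}\label{LD}
For every $\vep>0$ there are an arbitrarily large $L$ and a
$\delta>0$ with the following property. Let $W=\bigwedge^kK^0$ and
$\Lambda=\lambda_1+\dots+\lambda_k$, where $0<k<2r$, or let
$W=H^{st}$ and $\Lambda=1$. For each $N\in\N$ let $\mathcal W_N$ be
a family of at most $e^{\delta N}$ adapted sequences of decomposable
elements of $W$. Then for almost every $s$, all large $N$ and all
$(w_n)\in\mathcal W_N$, the inequalities
\[
\|w_n\|_{(n+1)L}\geq e^{(\Lambda-\vep)L}\|w_n\|_{nL},\qquad
\sup_{w\in W\setminus0}\frac{\|w\|_{(n+1)L}}{\|w\|_{nL}}
\leq e^{(\Lambda+\vep)L}
\]
hold for all but $\vep N/L$ of the indices $n<N/L$.
\end{lemma}

In particular, if $w_n=w\in K^0$ whenever $nL\geq t+O(1)$, where
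$t\leq N$, then for large $N$
\begin{equation}\label{growth}
\|w\|_N\geq e^{\lambda(N-t)-3\vep N}\|w\|_t .
\end{equation}

For $\mu$-almost every $X$ let $\ee=\ee(X)\in K^0$ be a unit vector
in the Oseledets line of $\lambda$. Let $\widehat\mu$ be the law of
$(X,\R\ee(X))$.

\begin{lemma}\label{regular}
For almost every $s$ the following hold.
\begin{itemize}
\item[(i)] $K^0$ has a basis $(\mathbf b_i)$ with
$\|\sum a_i\mathbf b_i\|_t=e^{o(t)}\max_i|a_i|e^{\lambda_it}$,
uniformly in $(a_i)$.
\item[(ii)] $\|\gamma\|_t=e^{\lambda t+o(t)}$.
\item[(iii)] For each $R\in\N$ the sequence $(X_{kR},\R\gamma)$
equidistributes with respect to $\widehat\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{LD} to constant sequences. This gives (ii), and
shows that the norm of the $k$-th exterior power of the cocycle
grows at the exact rate $\lambda_1+\dots+\lambda_k$. So the cocycle
is Lyapunov regular along the orbit, which is (i); see \cite{Ka}. A
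limit measure in (iii) is $g_R$-invariant and projects to $\mu$. By
(ii) its mean expansion rate is the maximal one, $\lambda$. By
Oseledets' theorem it is carried by the top Oseledets line.
\end{proof}

\subsection{Diophantine properties}

\begin{lemma}\label{dioph}
For $\mu$-almost every $X$ there is $C$ such that
$|\ip{\ee}{c}|\geq C^{-1}(1+\|c\|_X)^{-C}$ for all non-zero
$c\in K_*$.
\end{lemma}

\begin{proof}
Let $c^0$ be the component of $c$ in $K^0$. Then $\|c^0\|_X$
satisfies a lower bound of the stated form. This needs proof only in
the tangent case. There $H^{st}$ is spanned by a Lebesgue random
pair of vectors of $K_\R$. Locally it passes within $\eta$ of a
given unit vector with probability $O(\eta)$, and the
Borel--Cantelli lemma applies.

The rotation by $\pi/2$ preserves $\mu$ and reverses $g_t$. Fix
$\vep<(\lambda-\lambda_2)/4$. By \eqref{growth} and Fubini's theorem
there is $\delta'>0$ such that, for $\mu$-almost every $X$, large
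$N$ and all $c\in K_*$ with $\|c\|_0\leq e^{\delta'N}$,
\[
e^{(\lambda-3\vep)N}\|c^0\|_0\leq\|c^0\|_{-N}\leq
e^{o(N)}\big(|\ip{\ee}{c}|\,e^{\lambda N}+\|c^0\|_0\,e^{\lambda_2N}\big).
\]
The second inequality holds because $\ee^\perp\cap K^0$ is the sum
of the Oseledets spaces other than that of $-\lambda$. Hence
$|\ip{\ee}{c}|\geq e^{-4\vep N}\|c^0\|_0$. Take the least allowed
$N$.
\end{proof}

The next proof uses the device of Eskin, Margulis and Mozes
\cite{EMMo} of following sublattices of all ranks at once.

\begin{lemma}\label{short}
Suppose that $K^0=K_\R$. There is $\theta_0\in(0,1)$ such that, for
almost every $s$ and all large $t$, every non-zero $c\in K_*$ with
$\ip{\gamma}{c}=0$ has $\|c\|_t>e^{\theta_0t}$.
\end{lemma}

\begin{proof}
Put $\kappa=\lambda/(4r)$ and $\vep=\kappa/(20r^2)$. Take a large
$L$ from Lemma~\ref{LD} and put $B=5rL$. For a primitive sublattice
$\Delta\subset K_*\cap\gamma^\perp$ of rank $i\in[0,2r-1]$, with
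covolume $\|\Delta\|'_n$, put
\[
\phi_n(\Delta)=\log\|\Delta\|'_n-\kappa nLi-Bi^2,\qquad
m_n=\min_\Delta\phi_n(\Delta).
\]
Then $|\phi_{n+1}-\phi_n|\leq B$. For a Euclidean norm,
$\|\Delta\cap\Delta'\|\,\|\Delta+\Delta'\|\leq\|\Delta\|\,\|\Delta'\|$.
So distinct sublattices of equal rank satisfy
$\phi_n(\Delta)+\phi_n(\Delta')\geq2m_n+2B$. Thus in each rank at
most one sublattice has $\phi_n<m_n+B$, and it is adapted.

Note that $\lambda_1+\dots+\lambda_i\geq\lambda$ for $0<i<2r$. By
Lemma~\ref{LD}, for all but $2r\vep N/L$ indices $n<N/L$ all these
sublattices have $\phi_{n+1}\geq\phi_n$, and then $m_{n+1}\geq m_n$.
Hence $m_n\geq-\kappa nL/2-O(1)$. Taking $\Delta$ of rank one gives
the lemma with $\theta_0=\kappa/3$.
\end{proof}

\section{Zippered rectangles and occupation entropy}\label{sec:towers}

\subsection{Paths}
We pass to the finite cover of $\cM$ on which a rightward horizontal
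separatrix, issuing from a zero $p$, is marked. Consider a surface
without horizontal or vertical saddle connections. An initial
segment of the separatrix is \emph{admissible} if the vertical leaf
of its right endpoint, followed up or down, reaches a zero before
meeting the segment again. Consecutive admissible segments are
related by Rauzy--Veech induction. Each is the base of a
decomposition of the surface into $d$ rectangles, where $d$ depends
only on the stratum (see \cite{Vi,Yo}).

For $n\in\Z$ let $I_n$ be the longest admissible segment of length
at most $e^{-n}$. For $x\in M$ let $v_n(x)$ be the rectangle over
$I_n$ which contains $x$, and let $\pi_n(x)$ be the point of its
base below $x$. If $m<n$, then $I_m$ cuts the rectangles of level
$n$ into floors. The floor containing $x$ is the \emph{path} of $x$
from $m$ to $n$. Let $y_{m,n}(x)\in H_1(M,\Z)$ be the class of the
loop which follows $I_n$ from $p$ to $\pi_n(x)$, goes up to
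$\pi_m(x)$, and returns to $p$ along $I_m$. Let $Y_{m,n}\in K_*$ be
its projection and put
\[
S_{m,n}=\ip{\gamma}{y_{m,n}}=\ip{\gamma}{Y_{m,n}}\in\Z .
\]
These are functions of the path, and $y_{k,n}=y_{k,m}+y_{m,n}$.

We regard them as random variables for the area measure $\PP$. Given
$v_n$, the height of $x$ in its rectangle determines the paths below
level $n$, and $\pi_n(x)$ determines the paths above level $n$. So
these two families are independent given $v_n$. We call this the
\emph{Markov property}.

Label the lifts of $p$ to $\widetilde M_\gamma$ by $\Z$. For
$\tilde x\in\widetilde M_\gamma$ over $x$, let $a_n(\tilde x)$ be
the label reached by going down to a lift of $I_n$ and then to the
left. Then
\begin{equation}\label{labels}
a_m(\tilde x)-a_n(\tilde x)=S_{m,n}(x).
\end{equation}
The same holds on $\widetilde M_K$, with labels in $K_*$ and with
$Y_{m,n}$ in place of $S_{m,n}$.

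Near $\mu$-almost every surface, the rectangles of finitely many
given levels persist, with the same classes $y_{m,n}$ and with
continuously varying sides. A \emph{box} is a non-empty relatively
compact open set on which the rectangles of level $0$ persist and
have sides bounded above and below. Given a finite union $U$ of
boxes, we call $n\in\Z$ \emph{thick} if $X_n\in U$. Along an
equidistributed orbit, consecutive thick times near $n$ differ by
$o(n)$. It follows that, uniformly in $x$ and $0\leq m<n$,
\begin{equation}\label{size}
\|y_{n,n+1}\|_n+\|Y_{n,n+1}\|_n\leq e^{o(n)},\qquad
|S_{m,n}|\leq e^{\lambda n+o(n)}.
\end{equation}
Indeed, at the first thick time $n'>n$ the loop defining $y_{n,n+1}$
has length $O(e^{n'-n})$. The second bound then follows from
Lemma~\ref{regular}(ii). For $\mu$-almost every surface it holds
with $\ee$ in place of $\gamma$. Comparing heights, we also see that
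there are at most $C_Ue^{n-m}$ paths between thick times $m<n$.
Hence there are at most $e^{n-m+o(n)}$ paths in general.

\subsection{The entropy}
We write $H$ for Shannon entropy.

\begin{lemma}\label{entropy}
There is $h=h(K)\in[0,1]$ such that $H(Y_{0,n})/n\to h$,
$\mu$-almost everywhere and in $L^1(\mu)$. For $\mu$-almost every
surface,
\[
-\tfrac1n\log\PP\big(Y_{0,n}=Y_{0,n}(x)\big)\to h
\quad\text{in probability},
\]
and \eqref{occupation} holds uniformly over regular vertical
segments. In the tangent case $h=1$.
\end{lemma}

\begin{proof}
Let $f(X)$ be the mean over $x$ of the logarithm of the height of
$v_0(x)$. Given $v_n$, the probability of a floor is a ratio of two
heights. So the conditional entropy of the path from $0$ to $n$ is
$n+f(g_nX)-f(X)$. A coboundary which is bounded below has integral
zero, and therefore
\begin{equation}\label{pathentropy}
\int H(\text{path from $0$ to $n$}\mid v_n)\,d\mu=n .
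\end{equation}
Let $\iota_n(X,x)$ be the information of $(Y_{0,n},v_0)$ given
$v_n$, that is, minus the logarithm of the conditional probability
of the value taken at $x$. By the Markov property $\iota_n$ is
subadditive over $g_1$ on $\cM^*$. By Kingman's theorem and
\eqref{pathentropy}, $\iota_n/n$ converges almost everywhere and in
$L^1$ to a constant $h\in[0,1]$. In $L^1(\PP)$ the function
$\iota_n$ is within $3\log d$ of the information of $Y_{0,n}$. Also
$H(Y_{0,n})$ is subadditive. This proves the first two limits. In
the tangent case $\hol(Y_{0,n})=\hol(y_{0,n})$, so $Y_{0,n}$ and
$v_n$ determine the floor, and $h=1$.

Given $T$, choose a thick $n=\log T-o(\log T)$ with
$Te^{-n}\to\infty$. A vertical segment of length $T$ consists of
$e^{o(n)}$ complete crossings of rectangles of level $n$, and two
ends of relative length $o(1)$. The occupation law of a crossing of
$v$ is a translate of the law of $Y_{0,n}$ given $v_n=v$. Since the
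area of $v$ is bounded below, this law has entropy $hn+o(n)$. Mixing
$e^{o(n)}$ laws adds $o(n)$ to the entropy.
\end{proof}

Corollary~\ref{strata} follows from Theorem~\ref{main}(1) with
$K=H_1(M,\Q)$, by Lemma~\ref{entropy} and (K2).

\section{A dimension formula}\label{sec:dim}

We use entropy at a scale as in Varj\'u \cite{Va}. Let $Z$ be a real
random variable with finitely many values, and let $u\in\R$. Put
\[
H(Z;u)=\int_0^1H(\lfloor e^{-u}Z+t\rfloor)\,dt,\qquad
D(Z;u)=\frac{H(Z;u)-H(Z;u+\log2)}{\log2}.
\]
Thus $D(Z;u)$ is the mean conditional entropy, in bits, of the half
of a grid cell of length $2e^u$ given the cell. It lies in $[0,1]$,
is concave in the law of $Z$, and is translation invariant. Hence it
does not decrease when an independent variable is added to $Z$.
Moreover
\begin{equation}\label{integral}
H(Z;u)-H(Z;u')=\int_u^{u'}D(Z;w)\,dw+O(1).
\end{equation}
Let $f_u$ be the density of $Z$ plus an independent uniform variable
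on $[0,e^u]$. Its differential entropy is $H(Z;u)+u$. For an
independent fair coin $\beta\in\{0,1\}$ put
\[
J_u(w)=H(Z+w\beta;u)-H(Z;u),\qquad V_u(w)=\|f_u-f_u(\cdot-w)\|_1 .
\]
Then $J_u(w)$ is the Jensen--Shannon divergence of $f_u$ and its
translate, and $f_{u+\log2}$ is the mean of $f_u$ and
$f_u(\cdot-e^u)$. With Pinsker's inequality this gives
\begin{equation}\label{JS}
\begin{gathered}
V_u(w)^2/8\leq J_u(w)\leq V_u(w)\leq2|w|e^{-u},\qquad
V_{u+\log2}\leq V_u,\\
J_u(e^u)=(1-D(Z;u))\log2 .
\end{gathered}
\end{equation}

Fix integers $q>\ell\geq0$. Call the intervals $[kq,kq+\ell]$
\emph{short} and the intervals $[kq+\ell,(k+1)q]$ \emph{long}. Let
$\cV$ be the sequence of the rectangles $v_n(x)$ at all their
endpoints. A superscript $\cV$ refers to the conditional law given
$\cV$. For this law the paths over different intervals are
independent. For multiples $m<n$ of $q$ write
$Y_{m,n}=Y'_{m,n}+Y''_{m,n}$, where $Y'$ is the sum over the long
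intervals and $Y''$ the sum over the short ones. Define $S'$ and
$S''$ likewise. By Kingman's theorem on $\cM^*$, the ratio
$H^\cV(Y'_{0,n})/n$ converges almost everywhere to a constant $h'$.
By \eqref{pathentropy},
\begin{equation}\label{thinned}
h-(\ell+2\log d)/q\leq h'\leq h .
\end{equation}

\begin{proposition}\label{dimension}
Almost everywhere on $\cM^*$,
$\frac1nH^\cV(\ip{\ee}{Y'_{0,n}};0)\to\min(h',\lambda)$.
\end{proposition}

\begin{proof}
All laws are conditional on $\cV$, and all times are multiples of
$q$. Put $Z_{m,n}=\ip{\ee}{Y'_{m,n}}$ and let $D_\infty(u)$ be the
increasing limit of $D(Z_{-m,m};u)$. Applying $g_k$ shifts the
levels by $k$ and the variable $u$ by $\log\|\ee\|_k$. So the
integral of $D_\infty$ from $0$ to $\log\|\ee\|_n$ is a Birkhoff
sum. Hence $D_\infty$ has a mean value $\overline D$ on
$[0,\infty)$, which is almost surely constant.

The integral $\int_{-q}^q(D_\infty(u)-D(Z_{-m,m};u))\,du$ tends to
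$0$ in $L^1(\cM^*)$. The intervals of radius $q$ about the points
$\log\|\ee\|_k$ cover $\R$. Moreover
$D(Z_{0,n};u)\geq D(Z_{k-m,k+m};u)$ for $m\leq k\leq n-m$. So the
ergodic theorem, \eqref{size} and \eqref{integral} give
\begin{equation}\label{dimD}
H(Z_{0,n};0)=\overline D\lambda n+o(n).
\end{equation}
In particular $h'\geq\overline D\lambda$, which settles the case
$\overline D=1$.

Assume that $\overline D<1$. We claim that, for every $u$,
\begin{equation}\label{far}
\sup_{n>m}D(Z_{m,n};u)\to0\qquad(m\to\infty).
\end{equation}
Suppose instead that $D(Z_{m,n};u)>2\eta$ for infinitely many $m$
and some $n=n(m)$. From the law of $Z_{m,n}$ remove, as long as
possible, maximal multiples of measures $(\delta_z+\delta_{z+w})/2$
with $\eta e^u\leq w\leq2e^u$. What remains is supported on clusters
of diameter less than $\eta e^u$ which are more than $2e^u$ apart.
After normalization it therefore has $D\leq\eta$. So the removed
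mass is at least some $c(\eta)>0$.

Let $J$ and $V$ refer to $Z_{-m,m}$, and put $u_j=u+j\log2$. By
concavity, for each $k$ one of the removed pairs satisfies
\[
c(\eta)\big(J_u(w)-J_{u_k}(w)\big)\leq
\sum_{0\leq j<k}\big(D(Z_{-m,n};u_j)-D(Z_{-m,m};u_j)\big).
\]
The right side tends to $0$ as $m\to\infty$, and
$J_{u_k}(w)\leq2^{2-k}$. So there are $w_m\in[\eta e^u,2e^u]$ with
$V_u(w_m)\to0$. Dividing $e^{u_j}$ by $w_m$ with remainder, we get
from \eqref{JS}
\[
V_{u_j}(e^{u_j})\leq2^j\eta^{-1}V_u(w_m)+2^{2-j}.
\]
Thus $D_\infty(u_j)\to1$ as $j\to\infty$. By \eqref{integral} this
forces $\overline D=1$, a contradiction. This proves \eqref{far}.

We apply the ergodic theorem as before, now at negative times. By
\eqref{far} we get $\int_{-Cn}^0D(Z_{0,n};u)\,du=o(n)$ for every
$C$. By \eqref{size} and Lemma~\ref{dioph}, for some $C$ and large
$n$, distinct values of $Y'_{0,n}$ give values of $Z_{0,n}$ more
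than $e^{-Cn}$ apart. Hence
\[
H(Y'_{0,n})=H(Z_{0,n};-Cn)=H(Z_{0,n};0)+o(n),
\]
and \eqref{dimD} gives $h'=\overline D\lambda$.
\end{proof}

Take $\ell=0$ and let $q\to\infty$. By concavity and
\eqref{thinned} we obtain the following.

\begin{corollary}\label{nodrop}
If $h\leq\lambda$, then
$H(\lfloor\ip{\ee}{Y_{0,n}}\rfloor)=hn+o(n)$ for $\mu$-almost every
surface.
\end{corollary}

\section{Ergodicity}\label{sec:erg}

In this section $r\geq2$, so that $\lambda_2>0$. Put
$K_\Z=K\cap H_1(M,\Z)$ and let $\dist_t$ be the distance defined by
$\|\cdot\|_t$.

\subsection{Fourier decay}

\begin{lemma}\label{exclusion}
Let $U$ be a box and $q\in\N$. There are $\rho,c>0$ such that the
following holds for almost every $s$ and all large $N$. For every
$\xi$ with $\dist(\xi,\Z)\geq e^{-cN}$, at least $cN$ times
$t\in q\N\cap[0,N]$ satisfy $X_t\in U$ and
$\dist_t(\xi\gamma,K_\Z)\geq\rho$.
\end{lemma}

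\begin{proof}
Put $\vep=\lambda_2/20$ and take $L,\delta$ from Lemma~\ref{LD}. Let
$\eta>0$ be small in terms of these and of $U$. A \emph{visit} is a
time $t\in q\N$ with $X_t\in U$. The visits cut $[0,N]$ into
\emph{gaps}. By ergodicity and (K4) there is $T$ such that, for
large $N$, the gaps longer than $T$ have total length at most
$\eta N$. Choose $\rho$ so that over $U$ all non-zero vectors of
$K_\Z$ have norm greater than $2\rho e^{2T}$. Put
$c=\min(\eta/T,\lambda_2/4)$.

Suppose that the conclusion fails for some $\xi\in[0,1]$. A gap
$[t,t']$ between two visits is \emph{quiet} if $t'-t\leq T$ and
$\dist_t(\xi\gamma,K_\Z)<\rho$. The lattice point nearest to
$\xi\gamma$ does not change during a quiet gap. The other gaps have
total length at most $3\eta N$.

Let $m_n\in K_\Z$ be a point nearest to $\xi\gamma$ at the last
visit up to time $nL$, or $0$ if there is no such visit. If
$m_n\neq m_{n-1}$, then a non-quiet gap ends in $((n-1)L,nL]$. Let
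$l$ be the length of the first such gap. Then
$\|m_n-m_{n-1}\|'_n\leq Ce^{l+L}$. So, when $K_\Z$ is enumerated by
increasing $\|\cdot\|'_n$, the index $j_n$ of $m_n-m_{n-1}$
satisfies $\log j_n\leq C(l+L)$. Therefore $(m_n)$ is described by a
list of $O(\eta N)$ pairs $(n,j_n)$ with $\sum\log j_n=O(L\eta N)$.
Each such list defines an adapted sequence. For small $\eta$ there
are fewer than $e^{\delta N}$ lists.

We may thus apply Lemma~\ref{LD} to a plane in $K^0$ containing
$\gamma$ and the $K^0$-component of $m_n$, to the
$H^{st}$-component of $m_n$, and to the operator norm on $K^0$.
Apart from $3\vep N/L$ steps, the area of the plane grows by at
least $e^{(\lambda_1+\lambda_2-\vep)L}$, and no vector of $K^0$
grows by more than $e^{(\lambda_1+\vep)L}$. In such a step every
vector of the plane grows by at least $e^{(\lambda_2-2\vep)L}$. So
does the $H^{st}$-component, and hence so does $\xi\gamma-m_n$.

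Consider the $1$-Lipschitz function
$\phi(t)=\log\dist_t(\xi\gamma,K_\Z)$. For small $\eta$, the steps
meeting a non-quiet gap have total length at most $\vep N$. Hence
\[
\phi(N)-\phi(0)\geq(\lambda_2-10\vep)N-O(1)=\lambda_2N/2-O(1).
\]
But $\phi(N)\leq o(N)$, and $\phi(0)\geq-cN-O(1)$ since $\gamma$ is
primitive. This is a contradiction.
\end{proof}

\begin{lemma}\label{fourier}
There is $\ell$ such that for each $q>\ell$ some $c>0$ has the
following property. For almost every $s$, every $m\in q\N$, all
large $N\in q\N$ and all values of $\cV$,
\[
\sup_{\xi\in\R}\ |1-e^{2\pi i\xi}|\;
\big|\EE^\cV e^{2\pi i\xi S''_{m,N}}\big|\leq e^{-cN}.
\]
\end{lemma}

\begin{proof}
Take a $\mu$-typical surface and a rectangle $v$ of level $0$. The
first return loops to the base of $v$ generate $H_1(M,\Z)$. If
$\ell$ is large, then by minimality every rectangle $v'$ of level
$\ell$ runs through all of these loops. So, for all $v$ and $v'$,
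the differences of the values of $y_{0,\ell}$ on
$\{v_0=v,\ v_\ell=v'\}$ generate $H_1(M,\Z)$. The floors in this set
are equally likely, and these data are constant on some box $U$.

The intersection form is unimodular and $K_\R/K_\Z$ is compact. So,
given $\rho$, the modulus of
$\EE(e^{2\pi i\ip{\zeta}{y_{0,\ell}}}\mid v_0,v_\ell)$ is bounded
away from $1$, uniformly over $U$ and over $\zeta\in K_\R$ at
distance at least $\rho$ from $K_\Z$. Apply Lemma~\ref{exclusion}
and multiply over the short intervals. For $\xi$ exponentially close
to $\Z$ use the factor $|1-e^{2\pi i\xi}|$.
\end{proof}

\subsection{Invariant functions}

\begin{proof}[Proof of Theorem~\ref{main}, part (1) and last
assertion]
Let $F$ be a bounded invariant function on $\widetilde M_\gamma$.
Let $F_m(\cdot,a)$ be its restriction to the $a$-th lift of $I_m$,
and let $\overline F_m(v,a)$ be the mean of $F_m(\cdot,a)$ over the
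base of $v$. By \eqref{labels}, for $N>m$,
\begin{equation}\label{harmonic}
\overline F_m(v,a)=\EE\big(F_N(\pi_N,a-S_{m,N})\mid v_m=v\big).
\end{equation}
By the Markov property, $\overline F_m(v_m,a-S_{0,m})$ is the
conditional expectation of $F_0(\pi_0,a)$ given the path from $0$ to
$m$. It therefore converges to $F_0(\pi_0,a)$ almost surely. Recall
also that $\pi_N$ is independent of the paths below $N$, given
$v_N$.

Suppose that the deck group multiplies $F$ by $e^{2\pi i\xi}\neq1$.
Then \eqref{harmonic} and Lemma~\ref{fourier} give
$\overline F_m=0$ for all $m\in q\N$, and so $F=0$. Thus there is no
first integral.

Now let $h>\lambda$. Take $\ell$ from Lemma~\ref{fourier}, and by
\eqref{thinned} take $q$ with $h'>\lambda$. For $R\in q\N$, a
surface $X'\in\cM$ and a unit vector $w\in K^0$, put
\[
\Psi_R(X',w)=\EE\int_0^{\lambda R}
\big(1-D^\cV(\ip{w}{Y'_{0,R}};u)\big)\,du
+\big|\log\|w\|_{g_RX'}-\lambda R\big| .
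\]
This function is bounded, and continuous at $\widehat\mu$-almost
every point. By Proposition~\ref{dimension},
$\int\Psi_R\,d\widehat\mu=o(R)$. Fix $m\in q\N$. For $u$ between
$\log\|\gamma\|_{kR}$ and $\log\|\gamma\|_{(k+1)R}$, bound
$D^\cV(S'_{m,N};u)$ from below by $D^\cV(S'_{kR,(k+1)R};u)$. This
gives
\[
\EE\int_0^{\lambda N}\big(1-D^\cV(S'_{m,N};u)\big)\,du\leq
\sum_{k<N/R}\Psi_R\big(X_{kR},\gamma/\|\gamma\|_{kR}\big)+o(N).
\]
Use Lemma~\ref{regular}(iii), let $R\to\infty$ and apply
\eqref{integral}. We get $\EE H^\cV(S'_{m,N})\geq\lambda N-o(N)$.

Let $\nu'$ and $\nu''$ be the laws of $S'_{m,N}$ and $S''_{m,N}$
given $\cV$. They are supported in an interval of length
$e^{\lambda N+o(N)}$. With $c$ from Lemma~\ref{fourier}, write
$\nu'=\nu_1+\nu_2$, where $\nu_2$ consists of the atoms of mass
greater than $e^{-(\lambda-c)N}$. The entropy bound shows that the
expected mass of $\nu_2$ tends to $0$. By the Cauchy--Schwarz
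inequality and Parseval's identity,
\[
\|(\delta_0-\delta_1)*\nu''*\nu_1\|_1\leq
e^{\lambda N/2+o(N)}\,e^{-cN}\,e^{-(\lambda-c)N/2}\to0 .
\]
Hence $\EE\|(\delta_0-\delta_1)*\nu''*\nu'\|_1\to0$. By
\eqref{harmonic}, $\overline F_m(v,a)$ does not depend on $a$. So
$F$ descends to $M$, and it is constant for almost every $s$ by
\cite{KMS}.
\end{proof}

\section{Non-ergodicity}\label{sec:nonerg}

In this section $h<\lambda$. By Lemma~\ref{entropy} we are not in
the tangent case, so $K^0=K_\R$. Fix $\alpha\in(h/\lambda,1)$.

We will show that a trajectory which joins two typical points in
adjacent tiles of $\widetilde M_\gamma$ has bounded class in $K_*$.
A large class would produce a vector which grows too slowly under
the cocycle. On the other hand, this vector belongs to a short
adapted list, and Lemma~\ref{LD} forbids slow growth.

\subsection{The typical displacements}
A set of integers is \emph{$C$-thin} if, for all $0<a\leq b$, its
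intersection with any interval of length $b$ can be covered by
$C(b/a)^\alpha$ intervals of length $a$.

\begin{lemma}\label{structure}
For every $\vep>0$ there are $C,c>0$ such that, for almost every
$s$, all large $n$ and $0\leq m<n$, some set $B_{m,n}\subset\Z$ has
the following properties.
\begin{itemize}
\item[(i)] $\PP(S_{m,n}\notin B_{m,n})\leq e^{-cn}$.
\item[(ii)] $B_{m,n}$ is a union of at most $e^{\vep n}$ sets which
are $C$-thin and $e^{\lambda m-\vep n}$-separated.
\item[(iii)] $|B_{0,n}|\leq e^{(h+\vep)n}$, and
$\PP(S_{0,n}=a)\leq e^{-(h-\vep)n}$ for $a\in B_{0,n}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta$ be small. In this proof the constants implied by
$O(\eta)$ depend only on $\lambda$. Choose a finite union $U$ of
boxes with $\mu(U)>1-\eta$. Let $a_*>0$ be a lower bound for the
areas of the rectangles over $U$.

By Corollary~\ref{nodrop}, the entropy of $Y_{0,R}$ given
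$\lfloor\ip{\ee}{Y_{0,R}}\rfloor$ is $o(R)$. Together with
Lemma~\ref{entropy}, this shows that for $\mu$-almost every surface
and large $R$ there is $Q\subset K_*$ such that:
\begin{itemize}
\item $\PP(Y_{0,R}\notin Q)<\eta a_*$;
\item each $y\in Q$ has $|\log\PP(Y_{0,R}=y)+hR|<\eta R$ and
$|\ip{\ee}{y}|<e^{(\lambda+\eta)R}$;
\item a closed unit interval contains $\ip{\ee}{y}$ for at most
$e^{\eta R}$ elements $y\in Q$.
\end{itemize}
Also $|\log\|\ee\|_R-\lambda R|<\eta R$. These conditions persist
when the surface and the unit vector $\ee$ are perturbed.

Fix a large $R$ and put $\gamma_k=\|\gamma\|_{kR}$. Call the block
$[kR,(k+1)R]$ \emph{regular} if its ends are thick and
$(X_{kR},\gamma/\gamma_k)$ satisfies the conditions above, with a
set $Q_k$. By Lemma~\ref{regular}(iii), the other blocks have upper
density at most $3\eta$. Call a regular block \emph{useful} if
$\gamma_k=\max_{j\leq k}\gamma_j$. The quantity
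$\log(\max_{j\leq k}\gamma_j/\gamma_k)$ increases by at most $R$
over any block. Over a regular block it decreases by $\lambda R/2$
or drops to zero. So the useful blocks have lower density
$1-O(\eta)$.

Let $J(x)$ be the set of useful blocks $k$ in $[m,n]$ with
$Y_{kR,(k+1)R}(x)\in Q_k$. Given all the higher paths, a useful
block fails this condition with probability at most $\eta$. By
Azuma's inequality, outside an event of probability $e^{-c'n}$ the
blocks of $J(x)$ cover all of $[m,n]$ but a length $O(\eta)n$. Call
such $x$ typical.

Split each $Q_k$ into at most $e^{5\eta R}$ parts, on each of which
the values $\ip{\gamma}{y}$ are pairwise at least
$e^{3\eta R}\gamma_k$ apart. The \emph{type} of a typical $x$
consists of $J(x)$, the part used in each block of $J(x)$, and the
paths over the remaining intervals of $[m,n]$. By the bound on the
number of paths, there are $e^{O(\eta)n}$ types if $R$ is large.

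Fix a type. Then $S_{m,n}$ is a constant plus
$\sum_{k\in J}\ip{\gamma}{y_k}$, with $y_k$ in the given part of
$Q_k$. Along $J$ the numbers $\gamma_k$ increase by factors at least
$e^{(\lambda-\eta)R}$. So the sum over the blocks before $k$ varies
by at most $4e^{2\eta R}\gamma_k$. Hence two choices of $(y_j)$
whose last difference is at $k$ give sums at least $\gamma_k$ apart.
This proves the separation in (ii).

An interval of length $b$ determines the $y_k$ with $\gamma_k>b$.
The blocks with $e^{(\lambda+\eta)R}\gamma_k\leq a/4$ move the sum
by at most $a$. At most $3+\log(b/a)/((\lambda-\eta)R)$ blocks
remain, each with at most $e^{(h+\eta)R}$ choices. As
$(h+\eta)/(\lambda-\eta)\leq\alpha$, the set of sums is $C$-thin
with $C=C(R)$.

Finally let $m=0$. A type gives at most $e^{(h+\eta)n}$ sums. A type
and a sum determine $(y_k)$, so together they have probability at
most $(a_*^{-1}e^{-(h-\eta)R})^{|J|}$. Thus
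$\PP(S_{0,n}=a,\ x\text{ typical})\leq e^{-hn+O(\eta)n}$ for all
$a$. Let $B_{m,n}$ be the set of typical sums. For $m=0$ remove from
it the points $a$ with $\PP(S_{0,n}=a)>e^{-(h-\vep)n}$. There are at
most $e^{(h-\vep)n}$ of them, so a typical $x$ gives one with
exponentially small probability.
\end{proof}

\begin{lemma}\label{popular}
For every $\delta>0$ there is $\vep>0$ such that for every $C$ some
$\sigma>0$ has the following property. Let $t$ be large, and let
$A\subset\Z\cap[-e^t,e^t]$ be a non-empty union of at most
$e^{\vep t}$ sets which are $C$-thin. Then at most $e^{\delta t}$
integers $z$ satisfy $|A\cap(A+z)|\geq e^{-\sigma t}|A|$.
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 2.1]{Sh2}. For all
$\vep$ and $b_0$ there are $b\geq b_0$ and $\sigma'>0$ as follows.
Let $m$ be a large multiple of $b$, and suppose that the uniform
probability measures on $A,G\subset\Z/2^m\Z$ satisfy
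$\|\nu_A*\nu_G\|_2\geq2^{-\sigma'm}\|\nu_A\|_2$. Then a translate of
$A$ contains a non-empty set $A'$ with two properties. First, each
dyadic interval of length $2^{(j+1)b}$ which meets $A'$ has the same
number $R_j$ of dyadic subintervals of length $2^{jb}$ meeting $A'$.
Second, the number $k$ of indices $j$ with $R_j\geq2^{(1-\vep)b}$
satisfies $kb\geq\log_2|G|-\vep m$.

Let $G$ be the set of the integers $z$ in the statement. Choose
$b_0$ with $4C\leq2^{\vep b_0}$, and the least multiple $m$ of $b$
with $2^m>4e^t$. The Cauchy--Schwarz inequality, applied to
$\sum_{a\in A}(1_A*1_G)(a)$, gives
$\|\nu_A*\nu_G\|_2\geq e^{-\sigma t}\|\nu_A\|_2$. So the theorem
applies if $\sigma\leq\sigma'$. A translate of a $C$-thin set meets
at most $2^{(\alpha+\vep)b}$ of the $2^b$ subintervals of any dyadic
interval. It therefore contains at most a proportion
$2^{-(1-\alpha-2\vep)kb}$ of $A'$. Hence
$(1-\alpha-2\vep)kb\leq\vep m$, and $\log|G|=O_\alpha(\vep t)$.
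\end{proof}

\subsection{Trajectories between typical points}

\begin{proof}[Proof of Theorem~\ref{main}, part (2)]
Take $\theta_0$ from Lemma~\ref{short} and put $\theta=\theta_0/4$.
Take $L,\delta$ from Lemma~\ref{LD} for $\vep=\lambda_r\theta/4$.
Thickness will refer to a box which is relatively compact in a
larger box. To each large integer $\tau$ associate the last thick
time $t\leq(1-\theta)\tau$. Then $t=(1-\theta)\tau+o(\tau)$.

\emph{Step 1: a short adapted list.} For a small $\sigma>0$ put
\begin{gather*}
\nu_t(a)=\sum_v\PP(S_{0,t}=a\mid v_t=v),\qquad
A_t=\{a:\nu_t(a)\geq e^{-(h+\sigma)t}\},\\
G_t=\{z:|A_t\cap(A_t+z)|\geq e^{(h-4\sigma)t}\}.
\end{gather*}
As $t$ is thick, $\nu_t$ is comparable to the law of $S_{0,t}$.
Apply Lemma~\ref{popular} with $\delta/2$, and
Lemma~\ref{structure} with the parameter which it provides. We have
$|A_t|\leq de^{(h+\sigma)t}$ and
$|A_t\setminus B_{0,t}|=O(e^{(h+\sigma-c)t})$. Suppose that
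$5\sigma<c$ and put $A=A_t\cap B_{0,t}$. Then each $z\in G_t$
satisfies
\[
|A\cap(A+z)|\geq\tfrac12e^{(h-4\sigma)t}\geq e^{-6\sigma t}|A| .
\]
So we can fix $\sigma$, independently of $s$, such that
$|G_t|\leq e^{\delta t/2}$ for large $t$.

Let $C_1$ be a large constant. For large $t$, the measure $\nu_t$
does not change when $s$ is replaced by a parameter $s'$ without
vertical saddle connections with $|s-s'|\leq e^{-2(t+C_1)}$. Indeed,
the rectangles of level $t$ persist. The longer admissible segments
are obtained from $I_t$ by inverse Rauzy--Veech steps. These steps,
and all heights, depend only on imaginary parts of periods, which
$u_s$ preserves. For almost every $s$ no admissible segment has
length exactly $1$, so the same number of steps leads to $I_0$.

Put $n=\lceil(t+C_1)/L\rceil$. For each value of $s_n$ fix such a
parameter $s'$ with $s'_n=s_n$. For $i\leq e^{\delta\tau/2}$ let $z$
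be the $i$-th element of $G_t(s')$. Let $w$ be a
$\|\cdot\|'_n$-shortest vector of $K_*$ with $\ip{\gamma}{w}=1-z$,
or $0$ if there is no such $z$. The sequence equal to $0$ before the
index $n$, and to $w$ from then on, is adapted. As $t\leq\tau$ and
$i$ vary we obtain at most $e^{\delta\tau}$ sequences. So
\eqref{growth} applies to all these vectors $w$, with $N=\tau$.

By Lemma~\ref{short}, an equation $\ip{\gamma}{w}=1-z$ has at most
one solution in $K_*$ with $\|w\|_t=O(e^{\theta\tau})$. We conclude
that, for almost every $s$, large $\tau$ and $w\in K_*$,
\begin{equation}\label{listgrowth}
1-\ip{\gamma}{w}\in G_t,\quad\|w\|_t\leq e^{\theta\tau}
\quad\Longrightarrow\quad
\|w\|_\tau\geq e^{\lambda(\tau-t)-3\vep\tau}\|w\|_t .
\end{equation}
Fix such an $s$.

\emph{Step 2: typical points.} By Lemma~\ref{structure}(i),(iii) and
the Borel--Cantelli lemma, almost every $x$ has
$\nu_t(S_{0,t}(x))=e^{-ht+o(t)}$. Let $\eta$ be small, and now take
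$B_{t,\tau}$ from Lemma~\ref{structure} with parameter $\eta$. Let
$\mathcal Z_\tau(x)$ be the set of integers $z$ with
$|z|\leq e^{\lambda t+\eta\tau}$ which have the form
\[
z=1-\ip{\gamma}{w}-S_{t,\tau}(x)+b,\qquad
w\in K_*,\quad\|w\|_\tau\leq e^{\eta\tau},\quad b\in B_{t,\tau}.
\]
There are at most $e^{2r\eta\tau+o(\tau)}$ choices of $w$. For each
of them, Lemma~\ref{structure}(ii) leaves $O(e^{3\eta\tau})$ choices
of $b$. So $|\mathcal Z_\tau(x)|\leq e^{\sigma t}$ if $\eta$ is
small.

Given $v_t$, the set $\mathcal Z_\tau(x)$ is independent of
$S_{0,t}(x)$. Consider the event that
$\nu_t(S_{0,t})\leq e^{-(h-\sigma)t}$ and
$S_{0,t}\in A_t\cap(A_t+z)$ for some
$z\in\mathcal Z_\tau\setminus G_t$. Its probability is at most
\[
e^{\sigma t}\,e^{(h-4\sigma)t}\,e^{-(h-\sigma)t}=e^{-2\sigma t}.
\]
This is summable in $\tau$. So there are $\tau_0$ and a set
$\Omega\subset M$ of positive area such that, for $x\in\Omega$ and
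$\tau\geq\tau_0$,
\begin{equation}\label{typical}
\begin{gathered}
S_{0,t}(x)\in A_t,\qquad S_{t,\tau}(x)\in B_{t,\tau},\\
S_{0,t}(x)\notin A_t+z\quad\text{for all }
z\in\mathcal Z_\tau(x)\setminus G_t .
\end{gathered}
\end{equation}

\emph{Step 3: the connecting classes are bounded.} Let
$\tilde x,\tilde x'$ lie on one regular leaf, over points
$x,x'\in\Omega$, with $a_0(\tilde x)=1$ and $a_0(\tilde x')=0$. For
large $j$ the arc between them misses the lifts of $I_j$. Hence the
vectors $d_j=Y_{j,j+1}(x)-Y_{j,j+1}(x')$ vanish for large $j$. Put
$c_n=\sum_{j\geq n}d_j$. By \eqref{labels}, $\ip{\gamma}{c_0}=1$.

Use the basis of Lemma~\ref{regular}(i) to write $w=w^++w^-$,
according to the signs of the exponents. By that lemma and
\eqref{size}, uniformly in $x,x'$, the vector $c_0^+$ is bounded and
\begin{equation}\label{shadow}
\|c_n-c_0^-\|_n=\Big\|\sum_{j\geq n}d_j^+-\sum_{0\leq j<n}d_j^-\Big\|_n
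\leq e^{o(n)} .
\end{equation}
Write $c_0^-=\sum_{i>r}\beta_i\mathbf b_i$. Let $\tau\geq0$ be the
least integer with $\max_i|\beta_i|e^{\lambda_i\tau}\leq1$, and
suppose that $\tau$ is large. From \eqref{shadow} and
Lemma~\ref{regular}(i) we get
\begin{equation}\label{profile}
\begin{gathered}
\|c_\tau\|_\tau\leq e^{o(\tau)},\qquad
e^{\lambda_r\theta\tau-o(\tau)}\leq\|c_t\|_t\leq
e^{\lambda\theta\tau+o(\tau)},\\
\|c_t\|_\tau\leq\|c_0^-\|_\tau+\|c_t-c_0^-\|_\tau\leq
e^{\lambda\theta\tau+o(\tau)} .
\end{gathered}
\end{equation}
Now consider
\[
z=S_{0,t}(x)-S_{0,t}(x')=1-\ip{\gamma}{c_t}
=1-\ip{\gamma}{c_\tau}-S_{t,\tau}(x)+S_{t,\tau}(x').
\]
It belongs to $\mathcal Z_\tau(x)$, and $S_{0,t}(x)\in A_t+z$. So
$z\in G_t$ by \eqref{typical}. Then \eqref{listgrowth} gives
\[
\|c_t\|_\tau\geq
e^{\lambda\theta\tau+(\lambda_r\theta-3\vep)\tau-o(\tau)}
=e^{\lambda\theta\tau+\vep\tau-o(\tau)},
\]
which contradicts \eqref{profile}. Hence $\tau$ is bounded. So $c_0$
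lies in a finite set $\mathcal F\subset K_*\setminus\{0\}$ which
does not depend on $x,x'$.

\emph{Step 4: conclusion.} The norm of a non-zero vector of $K_*$ is
bounded below at thick times. So $w^+\neq0$ for all
$w\in\mathcal F$. If $x$ and $x'$ have the same path from $0$ to
$m$, then $\|c_0^+\|_0\leq e^{-\lambda_rm+o(m)}$. For large $m$ this
excludes $c_0\in\mathcal F$. Choose a subset $\Omega'\subset\Omega$
of positive area on which that path is constant. Then no regular
leaf joins the lift of $\Omega'$ with $a_0=1$ to the lift with
$a_0=0$. The flow is not ergodic.
\end{proof}

\section{Final arguments}\label{sec:final}

We prove Theorem~\ref{examples}. We first find a subbundle of rank
two with $h<\lambda$. We then pass to a branched cover which raises
the rank, while $h$ hardly increases and $\lambda$ hardly decreases.

\subsection{A torus with a pocket}
Cut the torus $\R^2/(2\Z)^2$ along a vertical unit segment. Glue two
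unit squares along three sides, and sew the resulting pocket into
the slit. We get a torus $E$ with a quadratic differential which has
two simple zeros and two simple poles. Its orientation double cover
$\widehat E$ is square-tiled. The part
$K_0\subset H_1(\widehat E,\Q)$ fixed by the involution is a copy of
$H_1(E,\Q)$, and has zero holonomy.

The surface $E$ has two vertical cylinders. One is the pocket, whose
core is contractible. The other has a non-separating core $\zeta$.
So a vertical affine multitwist $f$ acts on $K_0$ as a non-trivial
transvection along $\zeta$. A horizontal multitwist gives a
transvection in another direction. Hence $K_0$ is full.

The proof of the next lemma follows Erd\H{o}s' argument for Pisot
numbers, and uses the invariant functions of \cite{FU}.

\begin{lemma}\label{pisot}
$h(K_0)<\lambda(K_0)$.
\end{lemma}

\begin{proof}
Suppose that $h\geq\lambda$, and put
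$\Delta(u)=1-\liminf_nD(\ip{\ee}{Y_{-n,n}};u)$. Apply the proof of
Proposition~\ref{dimension} with $\ell=0$ and $q\to\infty$. By
concavity, $\Delta$ has mean value $0$ on $[0,\infty)$. Its integral
from $0$ to $\log\|\ee\|_n$ is then a Birkhoff sum of mean zero, so
it returns arbitrarily close to $0$ \cite{At}. As $\Delta\geq0$, it
follows that $\Delta$ vanishes almost everywhere on $[0,\infty)$,
for $\mu$-almost every surface. By \eqref{JS}, the characteristic
function of $\ip{\ee}{Y_{-n,n}}$ tends to $0$ at every non-zero
frequency.

Write $w=w^++w^-$ for the Oseledets splitting of $K_0\otimes\R$.
Both lines are irrational, and $\ip{\ee}{w}$ is a linear coordinate
for $w^-$. Hence $Y^-_{-n,n}$ equidistributes modulo $K_*$. On
$\widetilde M_{K_0}$ the limits
\[
\phi^+=\lim_{n\to\infty}a_n^+,\qquad\phi^-=\lim_{n\to\infty}a_{-n}^-
\]
exist uniformly, by \eqref{size} and its analogue for negative
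times. By \eqref{labels}, $Y^-_{-n,n}\equiv a_n^++a_{-n}^-$ modulo
$K_*$. So the equivariant map $\phi^++\phi^-$ sends area to the Haar
measure of $K_0\otimes\R$ for which $K_*$ has covolume one. The
function $\phi^+$ is invariant under the vertical flow. The function
$\phi^-$ is invariant under the horizontal flow, because $a_{-n}$ is
constant on the lifts of $d$ rectangles whose heights tend to $0$.

We restate this on the fixed surface $\widehat E$. For almost every
direction $\theta$, let $\rho_\theta$ span the stable line of the
corresponding Teichm\"uller ray. There is a locally bounded real
function $\phi_\theta$ on $\widetilde M_{K_0}$ which is invariant in
direction $\theta$ and satisfies
$\phi_\theta(c\cdot x)=\phi_\theta(x)+\ip{\rho_\theta}{c}$. By
ergodicity it is unique up to an additive constant. For almost every
pair $(\theta,\theta')$ and every bounded measurable set $Q$, we
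have shown that
\begin{equation}\label{areabound}
\operatorname{area}(Q)\,|\ip{\rho_\theta}{\rho_{\theta'}}|\leq
C\,\osc_Q\phi_\theta\;\osc_Q\phi_{\theta'} .
\end{equation}
Here $\osc$ is the essential oscillation, and $C$ depends only on
$\widehat E$.

Let $Q$ be a lift of the pocket, and lift $f$ so that it preserves
$Q$. Replace $\theta$, $\rho_\theta$ and $\phi_\theta$ by their
images under $f^k$. The right side of \eqref{areabound} does not
change. But $\ip{f_*^k\rho_\theta}{\rho_{\theta'}}$ is an affine
function of $k$, whose slope is a non-zero multiple of
$\ip{\zeta}{\rho_\theta}\ip{\zeta}{\rho_{\theta'}}\neq0$. This is a
contradiction.
\end{proof}

\subsection{Branched covers}
Let $g=r+1$. Choose a square-tiled surface $O\to\R^2/\Z^2$ in the
hyperelliptic component of $\mathcal H(2g-2)$ whose monodromy on
$\ker\hol$ is Zariski dense in $Sp(2r,\R)$. Such surfaces exist. The
square-tiled surfaces are dense, and by \cite[Theorem 1.3]{EFW} the
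exceptions lie in finitely many proper orbit closures.

Let $E_n\to E$ be the unramified cover associated with $nH_1(E,\Z)$.
Let $z\in E$ be the image of the marked zero $p$ of $\widehat E$,
and let $z_n\in E_n$ be one of its $n^2$ preimages. Pull back $O$ by
an orientation preserving homeomorphism
$(E_n,z_n)\to(\R^2/\Z^2,0)$. We obtain a cover $Z\to E_n$, branched
only over $z_n$. Let $M$ be the orientation double cover of $Z$. It
is square-tiled, and it covers $\widehat E$. Let
$K\subset H_1(M,\Q)$ be the transfer of the kernel of
$H_1(Z,\Q)\to H_1(E_n,\Q)$. Then $\dim K=2r$ and $K\subset\ker\hol$.

\begin{lemma}\label{exponent}
$K$ is full and $\lambda(K)\geq\frac{2r-1}{2r+1}\lambda(K_0)$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be a finite cover of the Teichm\"uller curve of
$M$, on which all these covering maps are defined and the cusp
monodromies are unipotent. A point of $\mathcal C$ gives a cover of
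Riemann surfaces $Z\to E_n$ with a single branch point. Equip $Z$
with the pullback of a holomorphic $1$-form on $E_n$. This defines a
holomorphic map from $\mathcal C$ to the Teichm\"uller curve of $O$.
Under it $\ker\hol$ pulls back to $K$, and $H^{st}$ pulls back to
$K_0$. The map is non-constant, since $K_0$ has infinite monodromy.
So its image on fundamental groups has finite index, and the
monodromy of $K$ is Zariski dense. Over a lattice surface this
implies that $K$ is full \cite{EMat,BF}.

By Yu and Zuo \cite{YZ}, the first two Harder--Narasimhan slopes of
the Hodge bundle on the Teichm\"uller curve of $O$ are in the ratio
$1:\frac{2g-3}{2g-1}$. The first is that of the tautological line,
which is a direct summand. Pulling back, we find a holomorphic line
subbundle $\mathcal L$ of $K\otimes\mathbb C$ with
$\deg\mathcal L=\frac{2r-1}{2r+1}\deg\mathcal L_0$, where
$\mathcal L_0$ is the Hodge line of $K_0$. The theorem of Eskin,
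Kontsevich, M\"oller and Zorich \cite{EKMZ} gives
$\lambda(K)\geq2\deg\mathcal L/|\chi(\mathcal C)|$. Kontsevich's
formula gives $\lambda(K_0)=2\deg\mathcal L_0/|\chi(\mathcal C)|$;
see \cite{BM}.
\end{proof}

\begin{lemma}\label{smallentropy}
For every $\eta>0$ there is $n$ such that $h(K)\leq h(K_0)+\eta$,
for all choices of $r$ and $O$.
\end{lemma}

\begin{proof}
Here $\mu$, the paths and the classes $Y$ refer to $\widehat E$ and
$K_0$. Fix $R$ with $\int H(Y_{0,R})\,d\mu<(h(K_0)+\eta/2)R$. Take a
typical $X_0$ in the orbit of $\widehat E$. Choose a uniform random
point $x$ of the corresponding cover $M$, and let $\bar x$ be its
image in $X_0$.

Let $\ell_k$ be the image in $E$ of the loop which defines
$y_{kR,(k+1)R}(\bar x)$. Lift it to $Z$ along the leaf of $x$, and
call the lift $\tilde\ell_k$. It starts along a lift $o_{k+1}$ of
the marked separatrix, and ends along a lift $o_k$. Let $\Sigma_N$
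be the sum of the relative homology classes of
$\tilde\ell_0,\dots,\tilde\ell_{N-1}$. Suppose that $NR$ is thick,
and condition on $v_{NR}$ and $o_N$. Then, up to a bounded
ambiguity, $\Sigma_N$ determines the tile of $\widetilde M_K$
occupied by a uniform point of a vertical segment, whose length is
comparable to $e^{NR}$. By \eqref{occupation}, at these times
\[
h(K)NR\leq H(\Sigma_N)+o(N).
\]

The class of $\tilde\ell_k$ and the lift $o_k$ are determined by
$o_{k+1}$ and the path of $\bar x$ from $kR$ to $(k+1)R$. Usually
less is needed. The possible loops $\ell_k$ lift, from a fixed base
point, into a bounded disc in the universal cover of $E$. The disc
depends only on $X_{kR}$. Map it to $E_n$, with base point given by
$o_{k+1}$. If its image avoids $z_n$, then the map lifts to $Z$. In
that case the class of $\tilde\ell_k$ and the lift $o_k$ are
determined by $o_{k+1}$ and $Y_{kR,(k+1)R}$.

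The base point in $E_n$ is uniformly distributed among the $n^2$
preimages of $z$, independently of $\bar x$. So the disc meets $z_n$
with probability at most $\min(1,C(X_{kR})/n^2)$, where the function
$C$ does not depend on $n$, $r$ or $O$. Apply the chain rule from
$k=N-1$ down to $k=0$, and then the ergodic theorem. We obtain
\[
R\,h(K)\leq\int\Big(H(Y_{0,R})+\min\big(1,C/n^2\big)\,
H(\text{path from $0$ to $R$})\Big)\,d\mu .
\]
By \eqref{pathentropy} and dominated convergence, the integral of
the second term tends to $0$ as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{examples}]
By Lemmas~\ref{pisot} and~\ref{smallentropy} we can fix $n$ so that
$h(K)$ is bounded, for all $r$, by a constant smaller than
$\lambda(K_0)$. By Lemma~\ref{exponent}, $h(K)<\lambda(K)$ for large
$r$. In almost every direction the flow on $\widetilde M_\gamma$ is
recurrent by \cite{HoW}. By Theorem~\ref{main} it is non-ergodic and
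has no first integral.

The deck group acts ergodically on the space of ergodic components.
If this space had an atom, it would be a single orbit with more than
one point, and a non-trivial character of that orbit would give a
first integral. So there are uncountably many ergodic components.
\end{proof}

\appendix
\section{Expansion of adapted vectors}

We prove Lemma~\ref{LD} along the lines of \cite{CE}. The main input
is a theorem of Bonatti, Eskin and Wilkinson
\cite[Theorem 1.3]{BEW}. It concerns an integrable
$SL(2,\R)$-cocycle over an ergodic measure $\mu$, with no proper
measurable invariant subbundle. Let $P$ be the upper triangular
group. The theorem states that every $P$-invariant lift of $\mu$ to
the projective bundle is carried by the top Oseledets space.

\begin{proof}[Proof of Lemma~\ref{LD}]
Let $\nu$ be a $P$-invariant lift of $\mu$ to the bundle of
decomposable lines of $W$. We claim that its mean expansion rate is
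$\Lambda$. For $H^{st}$ this is the theorem just quoted. For
$\bigwedge^kK^0$ we may assume by duality that $k\leq r$. The
isotropic $k$-planes span a subbundle $W_0$ with top exponent
$\Lambda$. It is irreducible by (K3). Its annihilator under the
symplectic pairing is an invariant complement. This complement
contains no non-zero decomposable element, since every $k$-plane
pairs non-trivially with some isotropic $k$-plane. Projection to
$W_0$ changes the logarithmic expansion by a coboundary. So the
claim follows from the theorem, applied to the image of $\nu$.

Let $X'$ be $\mu$-typical, and let $w_T$ be any decomposable unit
elements at $X'$. Average the point masses at $g_tu_s(X',\R w_T)$
over $t\in[0,T]$ and $s\in[-1,1]$. As $T\to\infty$, every limit is
$P$-invariant, and by (K4) it projects to $\mu$. So the mean over
$s$ of $\frac1T\log\|w_T\|_{g_Tu_sX'}$ tends to $\Lambda$. This
function of $s$ is uniformly bounded. By Oseledets' theorem its
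upper limit is at most $\Lambda$ for almost every $s$. Hence it
converges to $\Lambda$ in measure.

Let $U_L$ be the set of $X'$ satisfying two conditions. The norm of
$g_L$ on $W$ at $X'$ is less than $e^{(\Lambda+\vep)L}$. Every
decomposable unit element $w$ satisfies
\[
\operatorname{Leb}\big\{s\in[-1,1]:\|w\|_{g_Lu_sX'}\leq
e^{(\Lambda-\vep/3)L}\big\}<\vep/4 .
\]
By compactness $U_L$ is open, and we have shown that
$\mu(U_L)\to1$. Fix a large $L$ with $e^{2L}\in\N$ such that
$\mu(U_L)>1-\vep/4$ for each of the finitely many bundles $W$.

Let $(w_n)$ be adapted. Say that step $n$ \emph{fails} if
$\|w_n\|'_{n+1}<e^{(\Lambda-\vep/2)L}\|w_n\|'_n$. This event depends
only on $s_{n+1}$. Say that step $n$ is \emph{safe} if the
conditional probability of failure given $s_n$ is at most $\vep/4$.
Since $g_{nL}u_a=u_{ae^{2nL}}g_{nL}$ and $L$ is large, step $n$ is
safe whenever $X_{nL}\in U_L$. By Azuma's inequality, the
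probability that more than $\vep N/(2L)$ of the steps $n<N/L$ are
safe and fail is $O(e^{-\vep^2N/(8L)})$.

Put $\delta=\vep^2/(16L)$, sum over $\mathcal W_N$ and apply the
Borel--Cantelli lemma. By (K4), for almost every $s$ and large $N$,
at most $\vep N/(2L)$ indices $n<N/L$ have $X_{nL}\notin U_L$. The
remaining indices satisfy both inequalities of the lemma.
\end{proof}

\end{document}
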